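\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\im}{\mathrm i}
\newcommand{\eps}{\epsilon}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\title{Asymptotic localization for classical and quantum\\
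nonlinear lattices in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider anharmonic oscillators on $\Z^d$, coupled with strength $\eps$ and
in thermal equilibrium. An abstract theorem shows that energy and action stay
frozen up to times $\exp(c\log^2\eps^{-1}/\log\log\eps^{-1})$, uniformly in the
volume and without any disorder. It applies (i) to classical rotors and to the
discrete nonlinear Schr\"odinger equation, for which it gives the extension to
$d\geq2$ of asymptotic localization conjectured by De Roeck and Huveneers, and
(ii) to the Bose--Hubbard model at high density. The time scale is new also for
$d=1$. The proof combines a normal form in a graded algebra, modelled on that of
Bambusi, Gr\'ebert, Maspero and Robert, with a local partition of unity that is
invariant under the resonant motions.
\end{abstract}

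\section{Introduction}

This paper is about the transport of energy in lattices with Hamiltonian
\begin{equation}\label{H}
H=H_0+V,\qquad H_0=\sum_{x\in\Lambda}I_x^2,\qquad
V=\sum_{|x-y|\le1}g_{xy}b_{xy},\qquad |g_{xy}|\le\eps .
\end{equation}
Here $\Lambda$ is a box of $\Z^d$, $I_x$ is the action of a classical or quantum
oscillator at the site $x$, and $b_{xy}$ transfers action from $y$ to $x$. The
system is in a thermal state, so its energy is proportional to the volume. We
prove that the local actions and energies hardly change before the time
\begin{equation}\label{T}
T_\eps:=\exp\Big(c\,\frac{\log^2(1/\eps)}{\log\log(1/\eps)}\Big),
\end{equation}
with $c>0$ independent of $\Lambda$, and that the Green--Kubo integral truncated
at this time is $O(1/T_\eps)$. Slowness of transport beyond all orders in $\eps$
is called \emph{asymptotic localization}. Two features are new: (1) the dimension
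$d$ is arbitrary, and (2) the time is an explicit function of $\eps$ which
exceeds all powers.

We apply the result to
\begin{itemize}
\item[(i)] classical rotors and the discrete nonlinear Schr\"odinger equation
(DNLS), in a Gibbs state at any fixed positive temperature;
\item[(ii)] the Bose--Hubbard model, in the infinite temperature state with a
large number of particles per site.
\end{itemize}

The method comes from the work of Bambusi, Gr\'ebert, Maspero and Robert
\cite{BGMR} on the growth of Sobolev norms in linear Schr\"odinger equations.
Their idea is to perform the normal form directly on operators, in a graded
algebra where commutators are better than products. The homological equation is
solved by a Fourier expansion along the torus action generated by commuting
operators with integer spectrum, and finitely many conjugations produce an almost
conserved quantity. We do the same with the torus action generated by all the
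$I_x$. The gain in the commutators is essential for (ii): there the generators of
the conjugations are large operators, and only their commutators are small.

The new difficulty is that the divisors depend on the actions, so that resonances
occur at a positive density of sites and have to be kept in the normal form. We
show that, outside an event of probability $\eps^{cN}$, the resonances of order
at most $N$ form small clusters which the resonant motion cannot modify. Sharing
the energy of each cluster evenly among its sites gives a local energy density
that is almost conserved and still adds up to $H$. A covariance identity then
turns these local statements into a bound on transport. No step requires cutting
the lattice in two, and this is why the dimension plays no role.

\medskip
Nekhoroshev's theorem \cite{Nek,Pos} gives exponentially long stability of the
actions, with constants that degenerate as the number of degrees of freedom
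grows. For infinite lattices it was extended to localized or finite energy states
in \cite{BFG,BG}. At positive energy density, Carati \cite{Car} proposed to
estimate approximate integrals in mean square with respect to an invariant
measure, as we do here. A single extensive quantity can then be conserved for
stretched exponential times \cite{CM}; see \cite{ADHH} for quantum spin systems.
Such a conservation law does not prevent transport. For disordered chains,
asymptotic localization was proved by Huveneers \cite{Huv}.

The closest works are the following. De Roeck and Huveneers \cite{DH15} proved
asymptotic localization without disorder for the rotor and DNLS \emph{chains}, up
to times $\eps^{-n}$ for each fixed $n$. They conjectured that the same holds on
higher dimensional lattices, to which their proof does not extend. In \cite{DH14}
they treated lattice bosons with on-site energy $n^q$, $q>2$, which leaves out
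the Bose--Hubbard model ($q=2$). That model was treated by Bols and De Roeck
\cite{BD}, again for chains and polynomial times. From these papers we take the
resonant normal form with smooth cutoffs, and the idea of splitting the energy by
means of functions of the actions that are constant along the resonances. Our
confinement lemma is a variant of the geometric part of Nekhoroshev's theorem,
with the covolume weights of P\"oschel \cite{Pos}. To our knowledge no result of
this kind was available for (i) or (ii) when $d\geq2$.

We do not know whether \eqref{T} is optimal. Basko's nonrigorous analysis of the
disordered DNLS chain \cite{Bas} predicts time scales of the form
$\exp(c\log^3(1/\eps))$, which suggests that stretched exponential times should
not be expected.

\section{Main results}

\subsection{An abstract algebra of lattice observables}

Let $\Lambda\subset\Z^d$ be a finite box, $d\ge1$. Distances between sites are
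$\ell^1$ distances, $B(x,r)$ is the closed ball in $\Lambda$, and $(e_x)$ is the
canonical basis of $\R^\Lambda$. We treat two cases together. In the
\emph{classical} case $\hbar=0$, observables are complex functions on a phase
space, and $\{\cdot,\cdot\}$ is the Poisson bracket. In the \emph{quantum} case
$\hbar>0$, observables are operators, and $\{A,B\}=\frac{\im}{\hbar}[A,B]$. In
both cases the evolution $A(t)$ is generated by $A\mapsto\{H,A\}$.

We are given commuting real (selfadjoint) observables $I=(I_x)_{x\in\Lambda}$ and
observables $b_{xy}=b_{yx}^*$, $x,y\in\Lambda$, with $b_{xx}=I_x$. A \emph{word}
of length $p\ge0$ is a product $w=b_{x_1y_1}\cdots b_{x_py_p}$, and its
\emph{shift} is $k=\sum_i(e_{x_i}-e_{y_i})\in\Z^\Lambda$. For a smooth function
$F$ on $\R^\Lambda$ put
\[
\nabla_kF(I):=\int_0^1k\cdot\nabla F(I-s\hbar k)\,ds .
\]

\noindent{\bf Assumption I:}
\begin{itemize}
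\item[(i)] If $w$ has shift $k$, then $\{F(I),w\}=\im(\nabla_kF)(I)\,w$.
Functions of $I$ have vanishing brackets with each other.
\item[(ii)] $\{b_{xy},b_{x'y'}\}$ vanishes if $\{x,y\}\cap\{x',y'\}=\emptyset$.
Otherwise it is a linear combination of the $b_{zz'}$ with
$z,z'\in\{x,y,x',y'\}$, and the moduli of the coefficients add up to at most $2$.
\item[(iii)] A word with zero shift is a polynomial in $I$.
\item[(iv)] The Hamiltonian is \eqref{H}, with $g_{yx}=\overline{g_{xy}}$ and
$\hbar\le\eps$. In the classical case its flow is complete. In the quantum case
the Hilbert space is a direct sum of finite dimensional eigenspaces of
$\sum_xI_x$.
\end{itemize}

Thus the shift is the Fourier index of a word for the torus action generated by
$I$. In the quantum case (i) means that $wF(I)=F(I-\hbar k)w$. All our operators
then preserve the eigenspaces in (iv), so no question of domains arises. From (i)
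and the Leibniz rule we get, for words $w,w'$ with shifts $k,k'$,
\begin{equation}\label{bracket}
\{Fw,F'w'\}=FF'\{w,w'\}-\im F(\nabla_kF')\,ww'+\im F'(\nabla_{k'}F)\,w'w .
\end{equation}

\begin{definition}
A \emph{monomial} with support $S\subset\Lambda$, $S\neq\emptyset$, is a product
$F(I)w$, where $F$ is a bounded Borel function of $(I_x)_{x\in S}$ and all the
indices of $w$ belong to $S$. An \emph{interaction} is a finite list of
monomials, each given with a support. We denote a list and its sum by the same
letter. Supports, and norms defined through the coefficients $F$, refer to the
list.
\end{definition}

\subsection{Invariant states and the abstract theorem}

Let $\omega$ be a state (a probability measure or a density matrix) which is
invariant under the evolution, and let $\Pp$ be the law of $I$ in this state. Put
\[
\|A\|:=\omega(AA^*)^{1/2},\qquad
\Cov(A,B):=\omega(AB^*)-\omega(A)\overline{\omega(B)},\qquad
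\Var A:=\Cov(A,A).
\]
Fix $C_0\ge1$. For an interaction $A=\sum_\iota F_\iota w_\iota$ with words of
lengths $p_\iota$, put
\[
\nn A:=\sum_\iota(C_0p_\iota)^{p_\iota}\|F_\iota\|_{L^4(\Pp)}\qquad(0^0=1).
\]

\noindent{\bf Assumption II:}
\begin{itemize}
\item[(i)] $\|A\|\le\nn A$ for every interaction $A$.
\item[(ii)] If $k_1,\dots,k_r\in\Z^\Lambda$ are linearly independent,
$r\le\log(1/\eps)$ and $\rho\ge\eps$, then
$\Pp(|k_i\cdot I|\le\rho\ \text{for all }i)\le(C_0\rho)^r$.
\item[(iii)] If $A$ and $A'$ are supported in disjoint sets $S$ and $S'$, then
\[
|\Cov(A,A')|\le C_0|S||S'|\,2^{-\dist(S,S')}\nn A\,\nn{A'} .
\]
\end{itemize}

The total action and the energy are conserved. Their densities are $I_x$ and
\[
h_x:=I_x^2+\frac12\sum_{y:\,|y-x|\le1}(g_{xy}b_{xy}+g_{yx}b_{yx}).
\]
For $f:\Lambda\to\R$ let $\|\nabla f\|^2$ be the sum of $(f(x)-f(y))^2$ over the
edges of $\Lambda$.

\begin{theorem}\label{main}
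There are $\eps_0,c>0$, depending only on $d$ and $C_0$, with the following
property. Suppose that Assumptions I and II hold with $\eps\le\eps_0$. Let
$q_x=I_x$ or $q_x=h_x$, and put $Q_f:=\sum_xf(x)q_x$. Then, with $T_\eps$ as in
\eqref{T},
\begin{equation}\label{est}
\|Q_f(t)-Q_f\|\le\eps^{1/15}\Big(1+\frac{|t|}{T_\eps}\Big)\|\nabla f\|
\end{equation}
for all $f:\Lambda\to\R$ and all $t\in\R$.
\end{theorem}

Taking for $f$ the indicator function of a site, we obtain a Nekhoroshev estimate
in the thermodynamic limit:
\begin{equation}\label{nek}
\|I_x(t)-I_x\|+\|h_x(t)-h_x\|\le4\sqrt{2d}\,\eps^{1/15},\qquad|t|\le T_\eps .
\end{equation}
Taking for $f$ the first coordinate, $\mathcal J:=\{H,Q_f\}$ is the total current
of action or energy in that direction, and $\|\nabla f\|^2\le|\Lambda|$. Hence
the finite time Green--Kubo coefficient satisfies
\begin{equation}\label{GK}
\kappa(T):=\frac1{2T|\Lambda|}\Big\|\int_0^T\mathcal J(t)\,dt\Big\|^2
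\le\frac2T,\qquad0<T\le T_\eps .
\end{equation}

\begin{remark}
The bound \eqref{GK} is uniform in $\Lambda$, so the infinite volume limit can be
taken first. We do not control the subsequent limit $T\to\infty$, whose existence
is not known for these models. We have not optimized the exponent $1/15$.
\end{remark}

\subsection{Applications (i)}

\paragraph{Rotors.} On $(\R\times\R/2\pi\Z)^\Lambda$ consider
\begin{equation}\label{rot}
H=\sum_xI_x^2-\eps\sum_{\text{edges }\{x,y\}}\cos(\theta_x-\theta_y).
\end{equation}

\begin{corollary}\label{c:rot}
Let $d\ge1$, $\beta>0$, and let $\omega$ be the Gibbs measure proportional to
$e^{-\beta H}dI\,d\theta$. There are $\eps_0,c>0$, depending only on $d$ and
$\beta$, such that \eqref{est}--\eqref{GK} hold for all $\eps\le\eps_0$ and all
$\Lambda$.
\end{corollary}

\paragraph{Discrete nonlinear Schr\"odinger equation.} On $\mathbb C^\Lambda$
consider $\im\dot\psi_x=\partial H/\partial\bar\psi_x$, with $I_x=|\psi_x|^2$ and
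\begin{equation}\label{dnls}
H=\sum_x|\psi_x|^4+\frac{\eps}{2d}\sum_{\text{edges }\{x,y\}}|\psi_x-\psi_y|^2 .
\end{equation}

\begin{corollary}\label{c:dnls}
Let $d\ge1$, and let $\omega$ be proportional to
$e^{-\beta H-\mu\sum_xI_x}d\psi$, where either $\beta>0$ and $\mu\in\R$, or
$\beta=0$ and $\mu>0$. There are $\eps_0,c>0$, depending only on $d,\beta,\mu$,
such that \eqref{est}--\eqref{GK} hold for all $\eps\le\eps_0$ and all $\Lambda$.
\end{corollary}

\subsection{Applications (ii)}

\paragraph{The Bose--Hubbard model.} Let $a_x,a_x^*$ be bosonic annihilation and
creation operators, let $n_x=a_x^*a_x$, and put
\[
H_{\rm BH}=\sum_xE_x,\qquad
E_x=n_x^2+\frac J2\sum_{y:\,|y-x|=1}(a_x^*a_y+a_y^*a_x).
\]
As in \cite{BD}, $\omega$ is the state proportional to $e^{-\mu\sum_xn_x}$. We
denote its density by $M=\omega(n_x)$. The hopping constant $J\in\R$ need not be
small.

\begin{corollary}\label{c:bh}
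Given $d\ge1$ and $J$, there are $c,C,M_0>0$ such that, for the evolution
$A(t)=e^{\im tH_{\rm BH}}Ae^{-\im tH_{\rm BH}}$,
\begin{align*}
\Big\|\sum_xf(x)\big(n_x(t)-n_x\big)\Big\|&\le CM^{1-1/15}\|\nabla f\|,\\
\Big\|\sum_xf(x)\big(E_x(t)-E_x\big)\Big\|&\le CM^{2-1/15}\|\nabla f\|
\end{align*}
for all $\Lambda$, all $f$, all $M\ge M_0$ and all
$|t|\le\exp(c\log^2M/\log\log M)$.
\end{corollary}

\begin{remark}
The state $\omega$ is a mixture of Fock states, whose occupation numbers are
independent and have standard deviation of order $M$. So the corollary says that
a typical Fock state remembers the occupation of a given site, up to an error
$o(M)$, for all these times.
\end{remark}

\section{Proof of the abstract theorem}

\subsection{Scheme of the proof}

We use the parameters
\begin{equation}\label{par}
\gamma=\eps^{1/6},\quad\lambda=\gamma^2,\quad
N=\Big\lfloor\frac{c_0\log(1/\eps)}{\log\log(1/\eps)}\Big\rfloor,\quad
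K=2N,\quad R=10N^2 .
\end{equation}
Here $N$ is the order of the normal form, $\lambda$ is the width of the
resonances, and $c_0\in(0,1)$. We write $a\lesssim b$ if $a\le N^{CN}b$ with $C$
depending only on $d$ and $C_0$. Finitely many constants $C$ occur below, and
none depends on $c_0$ or on the step of an induction. Since $N^N\le\eps^{-c_0}$,
we can fix $c_0$ so that
\begin{equation}\label{moderate}
\text{every factor $N^{CN}$ that occurs is at most }\eps^{-1/100}.
\end{equation}
We then take $\eps_0$ small. In particular $N\ge10$ and $\hbar K^2\le\lambda/4$.

Theorem \ref{main} will follow from the existence of dressed densities.

\begin{theorem}\label{dressed}
Let $q_x=I_x$ or $q_x=h_x$. There are observables $\tilde q_x$ with
$\sum_x\tilde q_x=\sum_xq_x$, such that $\tilde q_x-q_x$ and $\{H,\tilde q_x\}$
are equal to interactions $Y_x$ and $G_x$, supported in $B(x,5R)$, with
\[
\nn{Y_x}\lesssim\eps^{1/12},\qquad\nn{G_x}\lesssim\gamma^{N/4}.
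\]
\end{theorem}

To construct them we conjugate $H$ to a resonant normal form
$\cH=\sum_z\fh_z$ (Subsections \ref{s:alg}--\ref{s:it}). We then build weights
$\bar\pi_{xz}(I)$ for which $\sum_z\bar\pi_{xz}\fh_z$ and
$\sum_z\bar\pi_{xz}I_z$ commute with $\cH$ outside a rare event (Subsection
\ref{s:geo}). Finally we undo the conjugation (Subsection \ref{s:dr}). All the
conjugations are truncated Lie series, so they are algebraic operations which
preserve locality.

\subsection{The grading}\label{s:alg}

For smooth $F$, and for an interaction $A$ with smooth coefficients $F_\iota$ and
supports $S_\iota$, put
\[
|F|_s:=\max_{|\alpha|\le s}\lambda^{|\alpha|}\sup|\partial^\alpha F|,\qquad
|A|_s:=\max_{y\in\Lambda}\sum_{\iota:\,y\in S_\iota}|F_\iota|_s .
\]

\begin{definition}
For $1\le j\le N$, $\cA_j$ is the class of interactions with smooth coefficients,
supports of diameter at most $j$, and words of length at most $j$. We set
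$\|A\|_{\cA_j}:=\gamma^{-j}|A|_{N+2-j}$.

For $0\le j\le N+1$ and $x\in\Lambda$, $\cB_j=\cB_j(x)$ is the class of
interactions with smooth coefficients, supports satisfying
$x\in S\subset B(x,3R+j)$, and words of length at most $j+2$. We set
$\|A\|_{\cB_j}:=\gamma^{-j}|A|_{N+1-j}$.
\end{definition}

For $A\in\cB_j(x)$ the number $|A|_0$ is the sum of the sup norms of all the
coefficients. Therefore
\begin{equation}\label{compare}
\nn{\mathbf 1_E(I)A}\lesssim\Pp(E)^{1/4}|A|_0
\qquad\text{for every Borel set }E\subset\R^\Lambda .
\end{equation}

\begin{lemma}\label{l:br}
The bracket maps $\cA_m\times\cA_j$ to $\cA_{m+j}$ if $m+j\le N$, and
$\cA_m\times\cB_j$ to $\cB_{m+j}$ if $m+j\le N+1$. In both cases
$\|\{A,A'\}\|\lesssim\lambda^{-1}\|A\|\,\|A'\|$ in the corresponding norms.
\end{lemma}

\begin{proof}
Monomials with disjoint supports $S,S'$ have zero bracket. Otherwise we use
\eqref{bracket} and give the result the support $S\cup S'$. Diameters and lengths
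are subadditive, so the conditions on supports and words hold. We have
\[
|FF'|_s\le2^s|F|_s|F'|_s,\qquad|\nabla_kF|_s\le|k|_1\lambda^{-1}|F|_{s+1}.
\]
By Assumption I(ii), $\{w,w'\}$ is a combination of words whose coefficients have
total modulus at most $2pp'$, where $p,p'$ are the lengths of $w,w'$. The sum
over the overlapping pairs $S,S'$ with $y\in S\cup S'$ costs a factor
$\max|S|+\max|S'|\lesssim1$. Hence
$|\{A,A'\}|_s\lesssim\lambda^{-1}|A|_{s+1}|A'|_{s+1}$. In each of the two cases,
the norms of both arguments control at least one more derivative than the norm of
the result.
\end{proof}

\subsection{Solution of the homological equation}

For a word $w$ with shift $k$, Assumption I(i) gives
\begin{equation}\label{freq}
\{H_0,Fw\}=\im\Omega_kFw,\qquad\Omega_k(I):=2k\cdot I-\hbar|k|^2 .
\end{equation}
We call a monomial $Fw$ \emph{resonant} if $F$ is supported in
$\{|\Omega_k|\le\lambda\}$. For $k=0$ this is no restriction.

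\begin{lemma}\label{l:hom}
For $A\in\cA_j$ there are $X,\langle A\rangle\in\cA_j$ such that all the
monomials of $\langle A\rangle$ are resonant and
\[
\{H_0,X\}=A-\langle A\rangle,\qquad
\|\langle A\rangle\|_{\cA_j}\lesssim\|A\|_{\cA_j},\qquad
\|X\|_{\cA_j}\lesssim\lambda^{-1}\|A\|_{\cA_j}.
\]
\end{lemma}

\begin{proof}
Fix a Gevrey cutoff $\chi$, equal to $1$ on $[-\frac12,\frac12]$ and supported in
$[-1,1]$, with $|\chi^{(l)}|\le C^{l+1}l!^2$. The function
$\chi_1(r)=(1-\chi(r))/r$ obeys bounds of the same form. On monomials define
\[
\langle Fw\rangle:=\chi(\Omega_k/\lambda)Fw,\qquad
X:=-\im\lambda^{-1}\chi_1(\Omega_k/\lambda)Fw .
\]
The equation follows from \eqref{freq}, and the supports do not change. Since
$\Omega_k$ is affine and $|k|_1\le K$, we have
$|\chi(\Omega_k/\lambda)|_{N+1}+|\chi_1(\Omega_k/\lambda)|_{N+1}\lesssim1$. This
gives the bounds.
\end{proof}

\subsection{The iterative lemma}\label{s:it}

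We introduce a bookkeeping variable $u$, put $H(u)=H_0+uV$, and compute with
polynomials in $u$ modulo $u^{N+1}$. The \emph{graded norm} of $\sum_ju^jA_j$ is
$\sum_j\|A_j\|_{\cA_j}$ if $A_j\in\cA_j$ for all $j$, and
$\sum_j\|A_j\|_{\cB_j}$ if $A_j\in\cB_j(x)$ for all $j$. For $X_m\in\cA_m$ the
map $D_m:=u^m\{X_m,\cdot\}$ is a nilpotent derivation of the bracket. Hence
$e^{D_m}$ is a finite sum and preserves brackets.

\begin{lemma}\label{l:nf}
There are $X_m,Z_m\in\cA_m$, $1\le m\le N$, such that
$\cT:=e^{D_N}\cdots e^{D_1}$ satisfies
\[
\cT H(u)=\cH(u):=H_0+\sum_{m=1}^Nu^mZ_m,\qquad\cT\sum_xI_x=\sum_xI_x .
\]
All the monomials of $Z_m$ are resonant, and $\|Z_m\|_{\cA_m}\lesssim\gamma^5$.
For the graded norm built on the classes $\cB_j(x)$, the map $\cT^{-1}$ has norm
at most $3$.
\end{lemma}

\begin{proof}
We have $\|V\|_{\cA_1}\le\nu:=(4d+1)\gamma^5$. Suppose that $m-1$ steps have
transformed $H(u)$ into $H_0+W$, where
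\[
W=\sum_{j<m}u^jZ_j+\sum_{j\ge m}u^jV_j,\qquad
\sum_{j\ge m}\|V_j\|_{\cA_j}\le\Big(1+\frac{m-1}N\Big)\nu ,
\]
and each $Z_j$ comes from Lemma \ref{l:hom} applied to an interaction of norm at
most $2\nu$. Apply that lemma to $V_m$, obtaining $X_m$ and
$Z_m=\langle V_m\rangle$. Then $\|X_m\|_{\cA_m}\lesssim\gamma^3$. By Lemma
\ref{l:br}, $D_m$ has norm $\lesssim\gamma$ for either graded norm, and by
\eqref{moderate} this norm is at most $1/N$. Since $D_mH_0=u^m(Z_m-V_m)$,
\[
e^{D_m}(H_0+W)=H_0+W+u^m(Z_m-V_m)
+\sum_{l\ge1}\frac{D_m^lW}{l!}+\sum_{l\ge1}\frac{D_m^l\,u^m(Z_m-V_m)}{(l+1)!}.
\]
The third term replaces $V_m$ by $Z_m$. The last two sums contain only powers
$u^j$ with $j>m$. Their graded norm is $\lesssim\gamma\nu$, hence at most
$\nu/N$. This closes the induction.

The components of a shift add up to zero, so $D_m\sum_xI_x=0$. Finally the norm
of $\cT^{-1}=e^{-D_1}\cdots e^{-D_N}$ is at most $(e^{1/N})^N\le3$.
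\end{proof}

Assign each monomial of the $Z_m$ to one site of its support. This gives
\[
\cH(u)=\sum_z\fh_z(u),\qquad\fh_z(u)=I_z^2+\sum_{m=1}^Nu^mZ_{m,z},
\]
where $\fh_z(u)$ is supported in $B(z,N)$.

\subsection{Geometry of the resonances}\label{s:geo}

In this subsection $I$ is a point of $\R^\Lambda$. Let $\cK$ be the set of
nonzero $k\in\Z^\Lambda$ with $|k|_1\le K$ whose support has diameter at most
$N$. It contains all the nonzero shifts that occur in $\cH$. Put
\[
\delta:=3\lambda,\qquad\Sigma_k:=\{I:|k\cdot I|\le\delta\},\qquad
\rho:=(3K)^{N+2}\delta\lesssim\lambda .
\]
A \emph{move} along $k\in\cK$ goes from $I\in\Sigma_k$ to a point
$I'\in\Sigma_k$ with $I'-I\in\R k$. A \emph{path} is a finite, possibly empty,
succession of moves. Its \emph{rank} is the dimension of the span of the vectors
$k$ it uses. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{l:drift}
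Any two points of a path of rank $j$ are at Euclidean distance at most
$2(3K)^j\delta$.
\end{lemma}

\begin{definition}
A vector $k\in\cK$ is \emph{accessible} from $I$ if some path of rank at most $N$
goes from $I$ to a point of $\Sigma_k$. It is \emph{nearly resonant} at $I$ if
$|k\cdot I|\le\rho$. The point $I$ is \emph{good at $x$} if the nearly resonant
vectors whose support meets $B(x,4R)$ span a space of dimension less than $N$.
\end{definition}

The set of points from which $k$ is accessible is a countable union of polyhedra,
hence Borel. By Lemma \ref{l:drift},
\begin{equation}\label{near}
\text{if a path of rank $\le N+1$ contains $I$ and meets $\Sigma_k$, then }
|k\cdot I|\le\rho .
\end{equation}
In particular accessible vectors are nearly resonant.

We shall use two elementary facts. First, the supports of a family of vectors of
rank $r$ are covered by the supports of $r$ of its members. Second, suppose that
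a set of sites is covered by $r$ sets of diameter at most $a$, and that any two
of its points are joined within it by a chain with steps at most $b$. Then its
diameter is at most $r(a+b)$, because a chain can be shortened until it visits
each covering set only once.

\begin{lemma}\label{l:acc}
\begin{itemize}
\item[(i)] Whether $k$ is accessible from $I$ depends only on the $I_y$ with $y$
at distance at most $3N^2$ from the support of $k$.
\item[(ii)] Let $I$ be good at $x$, let $I\to I'$ be a move, and let the support
of $k$ meet $B(x,3R)$. Then $k$ is accessible from $I$ if and only if it is
accessible from $I'$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a path of rank at most $N+1$ that ends in $\Sigma_k$. Among $k$ and the
vectors used by the path, link two vectors when their supports intersect, and let
$\mathcal C$ be the connected component of $k$. Moves along vectors outside
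$\mathcal C$ do not change the coordinates on the supports of the vectors of
$\mathcal C$. Omitting these moves we get a \emph{pruned} path, which has the
same starting point and still ends in $\Sigma_k$. The family $\mathcal C$ has
rank at most $N+2$. By the two facts above, the union of its supports has
diameter at most $2N(N+2)\le3N^2$. The pruned path involves only these
coordinates, which proves (i).

For (ii), suppose that $k$ is accessible from one of the two points. Prefixing
the move or its reverse, we get a path of rank at most $N+1$ that starts at the
other point, contains $I$, and ends in $\Sigma_k$. By \eqref{near}, $k$ and all
the vectors of this path are nearly resonant at $I$. The vectors of $\mathcal C$
are supported in $B(x,4R)$, so their rank is less than $N$, since $I$ is good.
The pruned path therefore shows that $k$ is accessible from the other point.
\end{proof}

Given $I$, call two sites $z,z'$ \emph{adjacent} if $|z-z'|\le2N$ and the support
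of some accessible vector meets $B(z,N)\cup B(z',N)$. Let $\Gamma_z(I)$ be the
connected component of $z$ for this relation, and define
\[
\pi_{xz}(I):=
\begin{cases}
\mathbf 1_{\Gamma_z}(x)/|\Gamma_z|&\text{if }\diam\Gamma_z\le R,\\
\delta_{xz}&\text{otherwise.}
\end{cases}
\]

\begin{lemma}\label{l:pi}
One has $0\le\pi_{xz}\le1$ and $\sum_x\pi_{xz}=1$. The function $\pi_{xz}$
vanishes if $|x-z|>R$, and depends only on the coordinates in $B(x,3R)$.
Moreover:
\begin{itemize}
\item[(i)] If $I$ is good at $x$ and $I\to I'$ is a move, then
$\pi_{xz}(I')=\pi_{xz}(I)$ for all $z$.
\item[(ii)] If $I$ is good at $x$ and $z,z'$ are adjacent, then
$\pi_{xz}(I)=\pi_{xz'}(I)$.
\item[(iii)] If no nearly resonant vector has support meeting $B(x,4R)$, then
$\pi_{xz}(I)=\delta_{xz}$ for all $z$.
\end{itemize}
\end{lemma}

\begin{proof}
The first three properties are clear. Let $|x-z|\le R$. Then $\pi_{xz}$ is
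determined by the adjacencies involving a site of $B(z,R)$, hence by the
accessibility of the vectors whose support meets $B(x,2R+3N)$. Lemma \ref{l:acc}
gives the statement on the coordinates, and also (i). In case (iii) each
$z\in B(x,R)$ is isolated.

For (ii) we may assume $|x-z|\le R$, since both sides vanish if neither site is
in $B(x,R)$. It is enough to prove that $\diam\Gamma_z\le R$. If not, $\Gamma_z$
contains a connected subset of $B(z,R+2N)$ of diameter greater than $R$. Each
site of this subset is within $3N$ of the support of an accessible vector. These
vectors are nearly resonant and their supports meet $B(x,4R)$, so their rank is
less than $N$. The subset is thus covered by fewer than $N$ sets of diameter at
most $7N$, and its steps are at most $2N$. Its diameter is then at most $9N^2<R$,
a contradiction.
\end{proof}

We now smooth the weights. Let $\varphi$ be a rescaled Gevrey probability
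density, supported in $[-\lambda/K,\lambda/K]$, with
$\|\varphi^{(l)}\|_{L^1}\le(CK/\lambda)^l\,l!^2$. Put
\[
\bar\pi_{xz}(I):=\int\pi_{xz}(I+\xi)\prod_y\varphi(\xi_y)\,d\xi .
\]
These functions have the locality properties of Lemma \ref{l:pi}, and
\begin{equation}\label{pibar}
\sum_x\bar\pi_{xz}=1,\qquad|\bar\pi_{xz}|_{N+1}\lesssim1 .
\end{equation}

Let $E_x^r$ be the set of $I$ for which there are $r$ linearly independent
vectors $k\in\cK$, with supports meeting $B(x,4R)$, such that
$|k\cdot I|\le2\rho$. This set depends only on the coordinates in $B(x,5R)$. The
number of vectors involved is at most $(2|B(x,5R)|+1)^{2N}\lesssim1$. A union
bound, Assumption II(ii) and \eqref{moderate} give
\begin{equation}\label{prob}
\Pp(E^1_x)\lesssim\lambda,\qquad\Pp(E^N_x)\le\gamma^N .
\end{equation}
Note that $2\lambda K\le\rho$. So if $I^*\notin E_x^N$, every point within
$\ell^\infty$ distance $2\lambda$ of $I^*$ is good at $x$. Similarly, if
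$I\notin E^1_x$, then $\bar\pi_{xz}(I)=\delta_{xz}$ for all $z$.

\subsection{Proof of Theorem \ref{dressed}}\label{s:dr}

Let $\fq_z(u)=I_z$ if $q_x=I_x$, and $\fq_z(u)=\fh_z(u)$ if $q_x=h_x$. Define
\[
\hat q_x(u):=\sum_z\bar\pi_{xz}(I)\,\fq_z(u),
\]
and give all its monomials the support $B(x,3R)$. By \eqref{pibar} and Lemma
\ref{l:nf}, its coefficients belong to the classes $\cB_j(x)$ and its graded norm
is $\lesssim1$. We say that an observable $A$ \emph{vanishes on}
$O\subset\R^\Lambda$ if $\mathbf 1_O(I)A=0$.

\begin{lemma}\label{l:van}
Let $I^*\notin E_x^N$, and let $O$ be the open cube
$|I-I^*|_\infty<\lambda$. Then every coefficient of the polynomial
$\{\cH(u),\hat q_x(u)\}$ vanishes on $O$.
\end{lemma}

\begin{proof}
Fix a real $u$ and omit it from the notation. We have
\begin{equation}\label{two}
\{\cH,\hat q_x\}=\sum_z\{\cH,\bar\pi_{xz}\}\fq_z
+\sigma\sum_{z,z'}(\bar\pi_{xz}-\bar\pi_{xz'})\{\fh_{z'},\fq_z\}.
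\end{equation}
Here $\sigma=\frac12$ for the energy, by antisymmetry of the bracket, and
$\sigma=1$ for the action, because $\sum_z\{\fh_{z'},I_z\}=0$. Let $I\in O$ and
$|\xi|_\infty\le\lambda/K$. Then $I+\xi$ is good at $x$.

In the first sum, a resonant monomial $Fw$ of $\cH$ with shift $k$ contributes
$-\im F(\nabla_k\bar\pi_{xz})w\,\fq_z$. Suppose that $k\ne0$ and $F(I)\ne0$. Then
$|k\cdot I|\le\lambda$, so $I+\xi+sk\in\Sigma_k$ for $|s|\le\lambda/K^2$. By
Lemma \ref{l:pi}(i), $s\mapsto\bar\pi_{xz}(I+sk)$ is constant on this interval.
Since $\hbar<\lambda/K^2$, we get $\nabla_k\bar\pi_{xz}(I)=0$. Hence the first
sum vanishes on $O$.

In the second sum only pairs with $|z-z'|\le2N$ contribute. Consider the bracket
of a monomial $Fw$ of $\fh_{z'}$ with a monomial $F'w'$ of $\fq_z$. If both
shifts are zero, it vanishes by Assumption I(iii) and (i). Suppose that the shift
$k$ of $w$ is not zero; the other case is symmetric. Each of the three
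coefficients in \eqref{bracket} contains the factor $F$ or $\nabla_{k'}F$. So it
vanishes at $I$ unless
\[
|k\cdot I|\le\frac\lambda2+\frac\hbar2|k|^2+\hbar|k||k'|\le\lambda .
\]
If this inequality holds, then $I+\xi\in\Sigma_k$ for all $\xi$ as above. Thus
$k$ is accessible from $I+\xi$, by the empty path, and $z,z'$ are adjacent at
$I+\xi$. Lemma \ref{l:pi}(ii) gives $\bar\pi_{xz}(I)=\bar\pi_{xz'}(I)$. Hence the
second sum also vanishes on $O$. As $u$ is arbitrary, so does each coefficient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dressed}]
Define $\tilde q_{x,j}$ and $\tilde q_x$ by
\[
\cT^{-1}\hat q_x(u)=\sum_{j=0}^Nu^j\tilde q_{x,j}\pmod{u^{N+1}},\qquad
\tilde q_x:=\sum_{j=0}^N\tilde q_{x,j}.
\]
By Lemma \ref{l:nf}, $\tilde q_{x,j}\in\cB_j(x)$ and
$\|\tilde q_{x,j}\|_{\cB_j}\lesssim1$. By \eqref{pibar}, $\sum_x\hat q_x(u)$
equals $\sum_zI_z$ or $\cH(u)$. Its image under $\cT^{-1}$ is $\sum_zI_z$ or
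$H_0+uV$. Therefore $\sum_x\tilde q_x=\sum_xq_x$.

Let $q^0_z$ stand for $I_z$ or $I_z^2$, according to the case. Then
\[
\tilde q_x-q_x=\sum_z(\bar\pi_{xz}-\delta_{xz})q_z^0
+\sum_{j=1}^N\tilde q_{x,j}+(q_x^0-q_x)=:Y_x .
\]
The coefficients of the first sum vanish outside $E^1_x$. By \eqref{compare} and
\eqref{prob}, $\nn{Y_x}\lesssim\lambda^{1/4}+\gamma+\eps\lesssim\eps^{1/12}$.

Next, with $\tilde q_{x,-1}=0$,
\[
\{H,\tilde q_x\}=\sum_{j=0}^NG_{x,j}+\{V,\tilde q_{x,N}\},\qquad
G_{x,j}:=\{H_0,\tilde q_{x,j}\}+\{V,\tilde q_{x,j-1}\}.
\]
Since $\cT$ preserves brackets,
\[
\sum_{j=0}^Nu^jG_{x,j}=\cT^{-1}\{\cH(u),\hat q_x(u)\}\pmod{u^{N+1}}.
\]
So $G_{x,j}$ is a combination of terms obtained by applying at most $N$ brackets
with the $X_m$ to coefficients of $\{\cH(u),\hat q_x(u)\}$.

If $A$ vanishes on an open cube, then $\{X_m,A\}$ vanishes on the concentric cube
whose radius is smaller by $\hbar N$. In the classical case this holds because
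the bracket is a differential operator. In the quantum case it follows from
$\mathbf 1_O(I)w=w\mathbf 1_O(I+\hbar k)$ and $|k|_\infty\le N$. As
$\hbar N^2<\lambda$, Lemma \ref{l:van} shows that $G_{x,j}$ vanishes near each
$I^*\notin E_x^N$. Consequently
\[
\{H,\tilde q_x\}=\mathbf 1_{E_x^N}(I)\sum_{j=0}^NG_{x,j}+\{V,\tilde q_{x,N}\}=:G_x .
\]
To estimate $G_{x,j}$ we use Lemma \ref{l:br} and \eqref{freq}, absorbing the
factors $I_y$ of $\Omega_k$ into the words. This writes $G_{x,j}$ as an
interaction in $B(x,4R)$, with words of length at most $N+3$ and coefficients
whose sup norms have sum $\lesssim1$. Lemma \ref{l:br} also gives
$|\{V,\tilde q_{x,N}\}|_0\lesssim\gamma^{N+1}$. By \eqref{prob} we conclude that
$\nn{G_x}\lesssim\gamma^{N/4}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{lemma}\label{l:cov}
Let $A_x$, $x\in\Lambda$, be interactions supported in $B(x,5R)$, with
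$\nn{A_x}\le\eta$ and $\sum_xA_x=0$. Then
$\Var\big(\sum_xf(x)A_x\big)\lesssim\eta^2\|\nabla f\|^2$ for every real $f$.
\end{lemma}

\begin{proof}
The rows and the columns of the matrix $C_{xy}=\Cov(A_x,A_y)$ add up to zero.
Therefore
\[
\Var\Big(\sum_xf(x)A_x\Big)=-\frac12\sum_{x,y}(f(x)-f(y))^2C_{xy}.
\]
By Assumption II, $|C_{xy}|\le\eta^2$ for all $x,y$, and
$|C_{xy}|\lesssim2^{10R-|x-y|}\eta^2$ for $|x-y|>10R$. Join each pair of sites by
a shortest path in $\Lambda$ and apply the Cauchy--Schwarz inequality along it.
This gives
\[
\sum_{|x-y|=r}(f(x)-f(y))^2\le r(2r+1)^{2d}\|\nabla f\|^2 .
\]
Summing over $r$ proves the lemma.
\end{proof}

We have $\sum_xY_x=0$ and $\sum_xG_x=\{H,\sum_xq_x\}=0$. Put
$Y_f=\sum_xf(x)Y_x$ and $G_f=\sum_xf(x)G_x$. Then
\[
Q_f(t)-Q_f=Y_f-Y_f(t)+\int_0^tG_f(s)\,ds .
\]
The left side has mean zero, and variances are invariant under the evolution. By
Theorem \ref{dressed} and Lemma \ref{l:cov},
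\[
\|Q_f(t)-Q_f\|\le2(\Var Y_f)^{1/2}+|t|(\Var G_f)^{1/2}
\lesssim\big(\eps^{1/12}+|t|\,\eps^{N/24}\big)\|\nabla f\| .
\]
By \eqref{moderate} and $N\ge10$, the left side is at most
$\eps^{1/15}(1+|t|\eps^{N/30})\|\nabla f\|$. In view of \eqref{par}, this is
\eqref{est} with $c=c_0/60$.\qed

\section{Applications}

It remains to verify Assumptions I and II for the three models. Constants in this
section do not depend on $\Lambda$ or on $\eps\le\eps_0$. We begin with two
observations.

In each model, $ww^*$ is a function of $I$ bounded by
$\prod_{i=1}^p(|I_{x_i}|+p)(|I_{y_i}|+p)$. By H\"older's inequality, Assumption
II(i) therefore follows from
\begin{equation}\label{mom}
\|I_x\|_{L^s(\Pp)}\le Cs\qquad\text{for all }s\ge1,\ x\in\Lambda .
\end{equation}
For II(ii), choose a set $S$ of $r$ sites on which the matrix $(k_1,\dots,k_r)$
has a nonzero minor, and condition on the other actions. The minor is an integer,
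so the event confines $(I_x)_{x\in S}$ to a set of volume at most $(2\rho)^r$. In
particular II(ii) holds when the $I_x$ are independent with uniformly bounded
densities.

\subsection{Rotors}

\begin{proof}[Proof of Corollary \ref{c:rot}]
Take $b_{xy}=e^{\im(\theta_x-\theta_y)}$ for $x\ne y$, and
$\{A,B\}=\sum_x(\partial_{I_x}A\,\partial_{\theta_x}B
-\partial_{\theta_x}A\,\partial_{I_x}B)$. Assumption I is immediate. The $I_x$
are independent Gaussian variables, independent of the angles. This gives
\eqref{mom} and II(ii).

The Dobrushin interdependence matrix $(c_{xy})$ of the law of the angles is
$O(\eps)$ on nearest neighbours and zero elsewhere. For small $\eps$ it follows
that $D_{xy}:=\sum_{n\ge0}(c^n)_{xy}\le2\cdot2^{-|x-y|}$. The covariance estimate
\cite[Proposition 8.34]{Geo} states that the covariance of two bounded real
functions of the angles is at most $\frac14\sum_{x,y}o_xD_{xy}o'_y$ in modulus,
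where $o_x$ and $o'_y$ are their oscillations in $\theta_x$ and $\theta_y$.

Let $A,A'$ have disjoint supports $S,S'$. Their conditional means given $I$ are
independent. Thus $\Cov(A,A')$ is the mean of the conditional covariance, and
\[
|\Cov(A,A')|\le C|S||S'|\,2^{-\dist(S,S')}\,
\omega\big(\sup_\theta|A|\,\sup_\theta|A'|\big).
\]
The last factor is at most $\nn A\,\nn{A'}$ if $C_0$ is large, by \eqref{mom}.
This is II(iii).
\end{proof}

\subsection{Discrete nonlinear Schr\"odinger equation}

\begin{proof}[Proof of Corollary \ref{c:dnls}]
Take $b_{xy}=\bar\psi_x\psi_y$ and
$\{A,B\}=\im\sum_x(\partial_{\psi_x}A\,\partial_{\bar\psi_x}B
-\partial_{\bar\psi_x}A\,\partial_{\psi_x}B)$. Then
\begin{equation}\label{gl}
\{b_{xy},b_{x'y'}\}=\im(\delta_{yx'}b_{xy'}-\delta_{xy'}b_{x'y}),
\end{equation}
and Assumption I holds. If $\beta=0$, the sites are independent and the $I_x$ are
exponential variables, so Assumption II holds as well. Let $\beta>0$. Given the
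other sites, $\psi_x$ has density proportional to
\begin{equation}\label{single}
\exp\big(-\beta|\psi_x|^4-\mu_x|\psi_x|^2+\operatorname{Re}(\bar\zeta\psi_x)\big),
\qquad|\mu_x|\le C,\quad|\zeta|\le C\eps\sum_{|y-x|=1}|\psi_y| .
\end{equation}

\emph{Moments.} The normalization of \eqref{single} is smallest at $\zeta=0$, by
symmetry. Hence the conditional mean of $e^{I_x}$ is at most $Ce^{|\zeta|^2}$.
The number $m:=\max_x\omega(e^{I_x})$ is finite, and for small $\eps$ H\"older's
inequality gives $m\le Cm^{1/2}$. So $m\le C^2$, which implies \eqref{mom}.

\emph{Small divisors.} Let $|S|=r\le\log(1/\eps)$, and let $\partial S$ be the
outer boundary of $S$. The terms of $V$ that involve $S$ are bounded by
$C\eps\sum_{y\in S\cup\partial S}I_y$. Given the sites outside $S$, the density
of $(I_x)_{x\in S}$ is therefore at most
$C^r\exp(C\eps\sum_{y\in\partial S}I_y)$. Since $C\eps|\partial S|\le1$, the
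exponential has mean at most $m$. This gives II(ii).

\emph{Correlations.} We use the following estimate \cite{Menz}. Let $e^{-U}$ be a
probability density on a product of Euclidean spaces, whose one-site conditional
laws have spectral gap at least $\varrho$. Suppose that
$|\nabla_x\nabla_yU|\le\kappa_{xy}$ for $x\ne y$, and that the matrix $\mathsf A$
with diagonal entries $\varrho$ and off-diagonal entries $-\kappa_{xy}$ is
positive definite. Then
\[
|\Cov(\Phi,\Phi')|\le\sum_{x,y}(\mathsf A^{-1})_{xy}
\|\nabla_x\Phi\|_{L^2}\|\nabla_y\Phi'\|_{L^2}.
\]
The potential in \eqref{single} is the sum of a uniformly convex function and a
bounded one, with bounds independent of $\zeta$. The Bakry--\'Emery and
Holley--Stroock criteria then give a uniform $\varrho>0$. Moreover $\kappa_{xy}$
is $O(\eps)$ for neighbours and zero otherwise, so
$(\mathsf A^{-1})_{xy}\le C2^{-|x-y|}$. The same holds after conditioning on any
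set of sites. In particular all the conditional variances of the $\psi_x$ are
uniformly bounded.

Let $A,A'$ be supported in $S,S'$. If $\dist(S,S')=1$, then II(iii) follows from
the Cauchy--Schwarz inequality. Otherwise let $\Phi$ be the conditional mean of
$A$ given the sites outside $S$, and define $\Phi'$ likewise. By the Markov
property $\Cov(A,A')=\Cov(\Phi,\Phi')$. The function $\Phi$ depends only on the
sites $y\in\partial S$. Its derivatives in $\psi_y$ are conditional covariances
of $A$ with linear functions of the neighbours of $y$, with bounded coefficients.
Hence $\|\nabla_y\Phi\|_{L^2}\le C\|A\|$, and similarly for $\Phi'$. The estimate
above now yields II(iii).
\end{proof}

\subsection{The Bose--Hubbard model}

\begin{proof}[Proof of Corollary \ref{c:bh}]
Put $\hbar=1/M$, $I_x=n_x/M$, $b_{xy}=a_x^*a_y/M$ and $H=H_{\rm BH}/M^2$. Then
$H$ has the form \eqref{H}, with $g_{xy}=J/M$ for neighbours and $g_{xx}=0$, and
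$h_x=E_x/M^2$. We take $\eps=\max(1,|J|)/M$. The canonical commutation relations
give \eqref{gl} and the rest of Assumption I.

The state $\omega$ is invariant and is a product state, so II(iii) holds. The
$n_x$ are independent geometric variables of mean $M$. This gives \eqref{mom},
and each value of $n_x$ has probability at most $\hbar$. For II(ii), choose $S$
as at the beginning of the section and fix the other occupation numbers. The map
$(n_x)_{x\in S}\mapsto(k_i\cdot n)_{i\le r}\in\Z^r$ is injective. The event
therefore has conditional probability at most
$(2\rho/\hbar+1)^r\hbar^r\le(3\rho)^r$.

The evolution generated by $H_{\rm BH}$ during a time $t$ is the evolution of
Theorem \ref{main} during the time $Mt$. For large $M$ the factor $M$ is absorbed
by decreasing $c$, and the corollary follows from \eqref{est}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{l:drift}}\label{app}

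For a subspace $L\subset\R^\Lambda$ spanned by integer vectors, let $P_L$ be the
orthogonal projection on $L$, and let $[L]$ be the covolume of the lattice
$L\cap\Z^\Lambda$ in $L$, with $[\{0\}]=1$. Since $[L]^2$ is a positive integer,
$[L]\ge1$. We claim that if the vectors of a path span a space $L$ of dimension
$j$, then every point $I$ of the path satisfies
\begin{equation}\label{claim}
[L]\,|P_LI|\le(3K)^j\delta .
\end{equation}
This proves the lemma, because two points of the path differ by a vector of $L$.

The claim is trivial for $j=0$. Let $j\ge1$ and fix a point $I$ of the path.
Starting from $I$, enlarge a subpath by one move at a time, at either end, until
its vectors span $L$. Just before the last enlargement they span a space $L'$ of
dimension $j-1$. Moreover an endpoint $I'$ of this subpath lies in $\Sigma_k$,
for some $k\in\cK$ with $L=L'\oplus\R k$. By induction,
\[
|P_{L'}I|,\ |P_{L'}I'|\le r:=(3K)^{j-1}\delta/[L'] .
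\]
Let $k^\perp=k-P_{L'}k$. Since $I-I'\in L'$,
\[
|k^\perp\cdot I|=|k^\perp\cdot I'|=|k\cdot I'-k\cdot P_{L'}I'|\le\delta+Kr .
\]
The lattice $(L'\cap\Z^\Lambda)\oplus\Z k$ is contained in $L\cap\Z^\Lambda$, so
$[L]\le[L']\,|k^\perp|$. By Hadamard's inequality, $[L']\le K^{j-1}$. Therefore
\begin{align*}
[L]\,|P_LI|&\le[L']\,|k^\perp|\Big(r+\frac{\delta+Kr}{|k^\perp|}\Big)
\le[L'](2Kr+\delta)\\
&\le2K(3K)^{j-1}\delta+K^{j-1}\delta\le(3K)^j\delta ,
\end{align*}
which is \eqref{claim}.\qed

\end{document}
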